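\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,a4wide}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Ex}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ddd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}

\title{Hidden resonances and convergent Birkhoff normal forms\\ of non-integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that convergence of the Birkhoff normal form at an elliptic equilibrium does not imply analytic integrability, even for Diophantine frequencies. This answers a question usually attributed to Eliasson. For every $n\ge2$ and every non-resonant $\omega\in\R^n$, we construct a real-analytic Hamiltonian with frequency vector $\omega$ whose normal form is a polynomial, while all its normalizing transformations diverge. The same is done for area-preserving maps of the plane. Our systems are $C^\infty$-conjugate to their normal forms, so Ito's convergence theorem fails for smooth first integrals. An integrable system has a ``hidden'' holomorphic torus action. We destroy it along resonant hypersurfaces without real points, in such a way that the energy remains the same function of the actions.
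\end{abstract}

\section{Introduction}\label{sec:intro}

Let $H$ be a real-analytic function near the origin of $(\R^{2n},\Omega=\sum\ddd x_j\wedge\ddd y_j)$ of the form
\begin{equation}\label{eq:H}
H=\langle\omega,I\rangle+O_3(x,y),\qquad I=(I_1,\dots,I_n),\quad I_j=\frac{x_j^2+y_j^2}2 .
\end{equation}
We assume throughout that the frequency vector $\omega\in\R^n$ is \emph{non-resonant}, i.e.\ $\langle k,\omega\rangle\ne0$ for all $k\in\Z^n\setminus\{0\}$. It is \emph{Diophantine} if $|\langle k,\omega\rangle|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all such $k$.

By Birkhoff's theorem \cite{bir}, there are a formal symplectic map $\Phi=\Id+O_2$ and a unique formal series $N$ such that $H=N(I\circ\Phi)$. We call $\Phi$ a \emph{normalizing transformation} and $N$ the \emph{Birkhoff normal form}. The Hamiltonian is \emph{analytically integrable} if it has $n$ real-analytic first integrals near the origin which are independent on a dense set.

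The following facts are known about the convergence of these series:
\begin{itemize}
\item[--] a convergent normalizing transformation exists if and only if $H$ is analytically integrable (Ito \cite{ito}; see also Vey \cite{vey}, and Zung \cite{zung} for the resonant case), and then $N$ converges too;
\item[--] the normalizing transformations are generically divergent (Siegel \cite{sie});
\item[--] the normal form itself can diverge (Gong \cite{gong}, Fayad \cite{fay}), and does so generically (P\'erez-Marco \cite{pm}, Krikorian \cite{kri});
\item[--] if $\omega$ is Diophantine and $N$ is a function of $\langle\omega,I\rangle$, then $H$ is analytically integrable (R\"ussmann \cite{rus}, Bruno \cite{bru}).
\end{itemize}

We are concerned with two groups of questions. The first one asks for a converse to the implication ``$H$ is integrable $\Rightarrow$ $N$ converges''. It is usually attributed to Eliasson; see the discussions in \cite{kri,lla}.
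\begin{itemize}
\item[(1a)] Suppose that $\omega$ is Diophantine and $N$ converges. Is $H$ analytically integrable?
\item[(1b)] Is this true for an area-preserving map of the plane near an elliptic fixed point with a Diophantine rotation number?
\end{itemize}
The second group is about the regularity of the integrals in Ito's theorem.
\begin{itemize}
\item[(2a)] Suppose that $H$ has $n$ commuting $C^\infty$ first integrals with quadratic parts $I_1,\dots,I_n$. Is $H$ analytically integrable?
\item[(2b)] Is this true if, moreover, $\omega$ is Diophantine and $N$ converges?
\end{itemize}

In this paper, we answer all four questions negatively (Theorems \ref{thm:flow} and \ref{thm:map}). Any non-resonant frequency vector and any number $n\ge2$ of degrees of freedom are allowed, and the normal form can be any member of an explicit class (Definition \ref{def:ram}). Normal forms with a nondegenerate Hessian at the origin do not belong to this class (Remark \ref{rem:scope}).

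Our method is related to the theory of hidden toric symmetries. Zung \cite{zung} showed that a convergent normalization amounts to a holomorphic torus action on a complex neighbourhood of the equilibrium. Kudryavtseva \cite[Theorem 2.2]{kud} showed how to read such an action from closed trajectories in complexified fibers. It is generated by the Mineur--Arnold actions, it persists under integrable perturbations, and it spreads by analytic continuation. Analogues of the last two properties appear when we construct a non-integrable system, as follows.
\begin{itemize}
\item We find a resonant hypersurface $\langle k,\nabla N\rangle=0$ which has a component disjoint from its complex conjugate. Such a \emph{hidden resonance} is invisible in the real phase space.
\item Near this component we add one resonant monomial to $H$. On a collar around it the torus action persists, and the energy is the \emph{same} function of the perturbed actions. However, these actions cannot be continued inside the collar.
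\item We glue the perturbed piece and its mirror image back into the complex ball. The normal form does not change, but the radius of convergence of the actions drops.
\end{itemize}
Repeating this at a sequence of hidden resonances which approach the origin, we obtain the example.

Remarks.

1) Near an \emph{invariant Lagrangian torus}, unstable analytic systems with a polynomial normal form were constructed by Farr\'e and Fayad \cite{far}. The unstable elliptic equilibria of \cite{fay} have divergent normal forms. A positive result for tori with zero frequency and special normal forms is due to de la Llave and Saprykina \cite{lla}.

2) For \emph{non-Diophantine} rotation numbers, Berger \cite{ber} constructed analytic pseudo-rotations with an unstable elliptic fixed point. To our knowledge, no counterexample to (1a) or (1b) was known for an elliptic equilibrium with Diophantine frequencies.

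3) It is a classical observation that a perturbation containing only ``one-sided'' harmonics does not change a normal form; compare Gasymov's isospectral complex potentials \cite{gas}. At an elliptic equilibrium such a perturbation is never real. Hidden resonances allow us to place the two conjugate harmonics in disjoint regions.

4) Analytic systems which are smoothly but not analytically integrable were found by Bolsinov and Taimanov \cite{bt} and by Gorni and Zampieri \cite{gz}. In those examples the obstruction is not located at a non-resonant elliptic equilibrium.

5) Producing analytic dynamical systems by changing a complex structure is a known technique, see \cite{mr,ber}. Our Lemma \ref{lem:glue} is a real symplectic analogue of Forstneri\v c's splitting lemma \cite{for}.

\section{Non-integrable systems with a prescribed normal form}\label{sec:results}

This section contains our answers to the questions (1a)--(2b).

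The formal series $\hat I_j:=I_j\circ\Phi$ are called the \emph{formal actions} of $H$. They do not depend on the normalizing transformation $\Phi$. Indeed, two such transformations differ by a formal symplectic map $\Psi=\Id+O_2$ preserving $N(I)$. By non-resonance, the first integral $I_j\circ\Psi$ of $N(I)$ is a series in $I$. Its flow is $2\pi$-periodic, so this series is linear, and hence equals $I_j$. Consequently, if one formal action diverges, then all normalizing transformations diverge.

\begin{Definition}\label{def:ram}
Let $N(I)=\langle\omega,I\rangle+O_2(I)$ be a convergent real power series with non-resonant $\omega$. We say that $N$ has a \emph{ramified frequency ratio} if there exist $a,b\in\Z^n\setminus\{0\}$, an integer $m\ge2$, a sign $\varkappa=\pm1$ and a convergent real series $w(I)\not\equiv0$ with $w(0)=0$ such that
\begin{equation}\label{eq:ram}
\frac{\langle a,\nabla N(I)\rangle}{\langle b,\nabla N(I)\rangle}=\lambda+\varkappa\, w(I)^m,\qquad
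\lambda=\frac{\langle a,\omega\rangle}{\langle b,\omega\rangle}.
\end{equation}
\end{Definition}

Since this ratio is not constant, $a$ and $b$ are linearly independent, and so $\lambda$ is irrational.

\begin{Theorem}\label{thm:flow}
Suppose $N$ has a ramified frequency ratio. Then, for every sufficiently small $R>0$ and every $\rho>0$, there exists a real-analytic Hamiltonian $H$ of the form \eqref{eq:H} with the following properties.

{\rm(a)} $H$ is holomorphic in the complex ball of radius $R$, and $|H-N(I)|\le\rho$ there.

{\rm(b)} $H=N(I\circ\Phi)$ on the real ball of radius $R$, where $\Phi=\Id+O_2$ is a $C^\infty$ symplectic embedding. In particular, the Birkhoff normal form of $H$ is the convergent series $N$, and $H$ has $n$ commuting smooth first integrals $I_j\circ\Phi$.

{\rm(c)} One of the formal actions of $H$ diverges. Hence all normalizing transformations diverge, and $H$ is not analytically integrable. If $n=2$, every analytic first integral near the origin is functionally dependent on $H$.
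\end{Theorem}

\begin{Ex}\label{exa:poly}
Let $n\ge2$, and let $\omega$ be any non-resonant vector, e.g.\ a Diophantine one. For the polynomial
$$
N_0=\langle\omega,I\rangle+I_2^3+I_3^2+\dots+I_n^2
$$
we have $\partial_2N_0/\partial_1N_0=\omega_2/\omega_1+3I_2^2/\omega_1$, so Theorem \ref{thm:flow} applies with $m=2$. It also applies to $N_0+N_0^2$, which has the same frequency ratios. The Hessian of $N_0+N_0^2$ has corank one at the origin, and is nondegenerate at all nearby points with $I_2\ne0$. In particular, this normal form is nondegenerate in the sense of R\"ussmann: its frequency map does not take values in a hyperplane.
\end{Ex}

The second theorem deals with maps. For a function $\theta(s)$, denote by $T_\theta$ the map of the plane which rotates the circle $(x^2+y^2)/2=s$ by the angle $\theta(s)$.

\begin{Theorem}\label{thm:map}
Let $\theta$ be a non-constant real-analytic germ at $0$ such that $\theta(0)/2\pi$ is irrational and $\theta'(0)=0$. Then there exists a germ $P$ of a real-analytic area-preserving map at an elliptic fixed point such that

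{\rm(a)} $P$ is conjugate to $T_\theta$ by a $C^\infty$ area-preserving map, so the Birkhoff normal form of $P$ is $T_\theta$;

{\rm(b)} $P$ is not analytically conjugate to $T_\theta$ by an area-preserving map, and has no non-constant analytic first integral near the fixed point.
\end{Theorem}

\begin{Remark}\label{rem:scope}
The assumption that $\theta$ is non-constant cannot be dropped. Indeed, by R\"ussmann's theorem a planar map with a Diophantine rotation number and a linear normal form is analytically linearizable. So, among the convergent normal forms of planar maps with a Diophantine rotation number, only those with $\theta'(0)\ne0$ remain undecided. Similarly, condition \eqref{eq:ram} forces the Hessian of $N$ to be degenerate at the origin. We make no claim about the questions (1a)--(2b) under the additional assumption that this Hessian is nondegenerate.
\end{Remark}

Theorems \ref{thm:flow} and \ref{thm:map} are proved in \S\ref{sec:proof}. Besides standard complex analysis, we use two published results.
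\begin{itemize}
\item \emph{Ito's theorem} \cite{ito}. An analytically integrable Hamiltonian \eqref{eq:H} has a convergent normalizing transformation. The same holds for an analytic area-preserving map of the plane which has a non-constant analytic first integral near an elliptic fixed point with an irrational rotation number.
\item \emph{Siu's theorem} \cite{siu}. A closed Stein submanifold of a complex manifold has a Stein open neighbourhood.
\end{itemize}

\section{Persistence of the toric symmetry around a resonance}\label{sec:collar}

We extend $\Omega$ and $I_j$ holomorphically to $\C^{2n}$, and denote by $\sigma$ the complex conjugation of $\C^{2n}$. A holomorphic function or map is called \emph{real} if it commutes with conjugation. Put
$$
\xi_j=\frac{x_j+iy_j}{\sqrt2},\quad \eta_j=\frac{x_j-iy_j}{\sqrt2},\qquad
X_f=i\sum_{j=1}^n\Big(\frac{\partial f}{\partial\eta_j}\frac{\partial}{\partial\xi_j}-\frac{\partial f}{\partial\xi_j}\frac{\partial}{\partial\eta_j}\Big).
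$$
Thus $I_j=\xi_j\eta_j$, and $X_f$ is the Hamiltonian vector field of $f$; we have $X_fg=-X_gf$. For $k\in\Z^n$, consider the monomial
$$
e_k=\prod_{j=1}^n\xi_j^{\max(k_j,0)}\eta_j^{\max(-k_j,0)} .
$$
Then $\overline{e_k\circ\sigma}=e_{-k}$, and the functions $I_j$ and $e=e_k$ satisfy
\begin{equation}\label{eq:br}
X_{I_j}I_l=0,\qquad X_{I_j}e=ik_je .
\end{equation}
The next lemma uses only these relations. So it also applies to the pull-backs of $I$ and $e_k$ under a symplectic map.

\begin{Lemma}\label{lem:collar}
Suppose $I=(I_1,\dots,I_n)$ and $e$ are holomorphic functions satisfying \eqref{eq:br} near a compact set $K\subset\C^{2n}$. Suppose $N$ is holomorphic near $I(K)$, and $\langle k,\nabla N(I)\rangle\ne0$ on $K$. Then the following holds near $K$ for all small $\eps\in\C$.

{\rm(a)} The equation
\begin{equation}\label{eq:t}
N(I+t_\eps k)=N(I)+\eps e
\end{equation}
has a unique small solution $t_\eps(z)$. It is holomorphic in $(z,\eps)$, and $t_0=0$.

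{\rm(b)} There exist symplectic embeddings $\delta_\eps$ of a neighbourhood of $K$, holomorphic in $(z,\eps)$, such that $\delta_0=\Id$ and
\begin{equation}\label{eq:delta}
(N(I)+\eps e)\circ\delta_\eps=N(I),\qquad (I+t_\eps k)\circ\delta_\eps=I .
\end{equation}
\end{Lemma}

In other words, $J=I+t_\eps k$ are the actions of the perturbed Hamiltonian $M_\eps=N(I)+\eps e$, and $M_\eps=N(J)$ with the unperturbed function $N$.

\begin{proof}
Part (a) is the implicit function theorem. Note that $t_\eps$ is a function of $I$ and $\eps e$.

(b) By \eqref{eq:br}, we have $X_{M_\eps}I=-i\eps e\,k$. Applying $X_{M_\eps}$ to the identity $N(J)=M_\eps$, we obtain
$$
\langle k,\nabla N(J)\rangle\,(X_{M_\eps}t_\eps-i\eps e)=0 .
$$
The first factor does not vanish. Hence the function $\chi_\eps:=t_\eps/(i\eps)$, which is holomorphic also at $\eps=0$, satisfies $X_{M_\eps}\chi_\eps=e$. Define $\delta_\eps$ by $\frac{\ddd}{\ddd\eps}\delta_\eps=X_{\chi_\eps}\circ\delta_\eps$ and $\delta_0=\Id$. Then
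$$
\frac{\ddd}{\ddd\eps}(M_\eps\circ\delta_\eps)=(e-X_{M_\eps}\chi_\eps)\circ\delta_\eps=0,
$$
which gives the first equality in \eqref{eq:delta}.

Since $\chi_\eps$ is a function of $I$ and $e$, the vector $X_{\chi_\eps}I$ is proportional to $k$. Therefore $J\circ\delta_\eps=I+t'k$ for a small function $t'$. By the first equality, $N(I+t'k)=N(I)$. The uniqueness in (a), applied at $\eps=0$, gives $t'=0$.
\end{proof}

\section{Symplectic regluing of a complex ball}\label{sec:glue}

All balls below are open balls in $\C^{2n}$ centred at the origin. We cut a ball into two overlapping pieces and reglue them by a symplectic map close to the identity. The following lemma identifies the result with a standard ball, after a slight shrinking.

\begin{Lemma}\label{lem:glue}
Let $\B'\Subset\B$ be two balls, and let $d:\overline\B\to\R$ be a continuous function with $d\circ\sigma=d$ and $d(0)>5$. Suppose we are given symplectic embeddings $\delta_\eps$ of a neighbourhood of $K=\{\frac12\le d\le5\}$, holomorphic in $(z,\eps)$, such that
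$$
\delta_0=\Id,\qquad \delta_{\bar\eps}\circ\sigma=\sigma\circ\delta_\eps .
$$
Then, for small $\eps$, there exist symplectic embeddings $\alpha_\eps$ and $\beta_\eps$, defined on fixed neighbourhoods of $\overline{\B'}\cap\{d\ge2\}$ and $\overline{\B'}\cap\{d\le3\}$ respectively, with the following properties:
\begin{itemize}
\item[\rm(i)] they are holomorphic in $(z,\eps)$ and real for real $\eps$, and $\alpha_0=\Id$, $\beta_0=\Id$;
\item[\rm(ii)] $\beta_\eps=\delta_\eps\circ\alpha_\eps$ on $\overline{\B'}\cap\{2\le d\le3\}$;
\item[\rm(iii)] $\alpha_\eps=\Id+O_2$ at the origin.
\end{itemize}
\end{Lemma}

\begin{proof}
{\em Step 1.} Let $D\subset\C$ be a small disk centred at $0$, and put
$$
U^{\rm out}=\B\cap\{d>1\},\qquad U^{\rm in}=\B\cap\{d<4\}.
$$
We glue $U^{\rm out}\times D$ and $U^{\rm in}\times D$ by identifying $(z,\eps)$ with $(\delta_\eps(z),\eps)$ whenever $z\in K\cap U^{\rm out}$ and $\delta_\eps(z)\in U^{\rm in}$.

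If $D$ is small, these conditions imply $1<d(z)<5$, so we identify open subsets. The graph of the identification is closed in the product of the two charts, because $K$ is compact. Hence the result is a Hausdorff complex manifold $\mathcal X$. It carries a holomorphic submersion $\pi=\eps:\mathcal X\to D$, a holomorphic symplectic form on the fibers of $\pi$, and an antiholomorphic involution $\sigma(z,\eps)=(\sigma z,\bar\eps)$. The fiber $\pi^{-1}(0)$ is the ball $\B$ with the form $\Omega$.

{\em Step 2.} By Siu's theorem, $\pi^{-1}(0)$ has a Stein neighbourhood $\mathcal U$. Replacing it with $\mathcal U\cap\sigma(\mathcal U)$, which is again Stein, we may assume that it is $\sigma$-invariant. By Cartan's Theorem B, there is a holomorphic vector field $V$ on $\mathcal U$ with $V\pi=1$. Averaging $V$ with its conjugate under $\sigma$, we make it real.

Fix a ball $\B''$ with $\B'\Subset\B''\Subset\B$. For small $\eps$, the flow of $V$ gives embeddings $\Theta_\eps:\B''\to\pi^{-1}(\eps)$. They are holomorphic in $(z,\eps)$ and compatible with $\sigma$, and $\Theta_0=\Id$.

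{\em Step 3.} Let $\Omega_\eps$ be the pull-back of the fiberwise symplectic form under $\Theta_\eps$, so $\Omega_0=\Omega$. The radial homotopy formula gives holomorphic $1$-forms $\vartheta_\eps$ on $\B''$ with $\ddd\vartheta_\eps=\partial\Omega_\eps/\partial\eps$. Define the vector fields $W_\eps$ by $i_{W_\eps}\Omega_\eps=-\vartheta_\eps$, and precompose $\Theta_\eps$ with their flow (Moser's method). After this, $\Theta_\eps$ is symplectic on a neighbourhood of $\overline{\B'}$. All these operations are compatible with $\sigma$.

For small $\eps$, the map $\Theta_\eps$ sends a neighbourhood of $\overline{\B'}\cap\{d\ge2\}$ into the chart $U^{\rm out}$, and a neighbourhood of $\overline{\B'}\cap\{d\le3\}$ into the chart $U^{\rm in}$. Let $\alpha_\eps$ and $\beta_\eps$ be its expressions in these charts. They satisfy (i) and (ii). To obtain (iii), we precompose both maps with the affine symplectic map
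$$
z\mapsto z_\eps+(\ddd\alpha_\eps(z_\eps))^{-1}z,\qquad\mbox{where}\quad z_\eps=\alpha_\eps^{-1}(0),
$$
which is holomorphic in $\eps$, real for real $\eps$, and equals $\Id$ for $\eps=0$.
\end{proof}

\section{Insertion of a hidden resonance}\label{sec:insert}

From now on, $N$ is a fixed series satisfying \eqref{eq:ram}. Choose a polydisk $\mathcal D\subset\C^n$ centred at $0$ on which $N$ and $w$ are holomorphic and $\langle b,\nabla N\rangle\ne0$. Fix an index $j$ with $(a_j,b_j)\ne(0,0)$.

\begin{Definition}\label{def:adm}
(A) A pair $(H,\Phi)$ is \emph{admissible} on a ball $\B$ if
\begin{itemize}
\item $H$ is a real holomorphic function near $\overline\B$;
\item $\Phi:T\to\C^{2n}$ is a real holomorphic symplectic map (not necessarily injective) on a $\sigma$-invariant open set $T\supset\overline\B\cap\R^{2n}$, with $I(\Phi(T))\subset\mathcal D$ and $\Phi=\Id+O_2$ at the origin;
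\item $H=N(I\circ\Phi)$ on $T\cap\B$;
\item the zero set $Y$ of the function $u:=w(I\circ\Phi)$ in $T\cap\overline\B$ is compact.
\end{itemize}

(B) A \emph{test disk} for $(H,\Phi)$ is a holomorphic map $\Delta$ from a neighbourhood of $\{|\tau|\le1\}$ to $T\cap\B$ such that $\Delta(0)$ is a real point of $Y$, and the functions
$$
u\circ\Delta,\qquad (u\circ\Delta)',\qquad \xi_l\circ\Phi\circ\Delta,\qquad \eta_l\circ\Phi\circ\Delta\qquad(1\le l\le n)
$$
have no zeros for $0<|\tau|\le1$.
\end{Definition}

If none of the functions in (B) vanishes identically, the last condition is achieved by replacing $\Delta(\tau)$ with $\Delta(c\tau)$ for a small $c>0$.

\begin{Proposition}\label{pro:step}
Suppose $(H,\Phi)$ is admissible on $\B$, and $\Delta$ is a test disk contained in a smaller ball $\B'\Subset\B$. Then, for small real $\eps$, there exist pairs $(H_\eps,\Phi_\eps)$, admissible on $\B'$, such that:

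{\rm(a)} As $\eps\to0$, we have $H_\eps\to H$ uniformly on $\overline{\B'}$, and $\Phi_\eps\to\Phi$ uniformly on a fixed complex neighbourhood of $\overline{\B'}\cap\R^{2n}$.

{\rm(b)} Let $\Delta_\eps$ be holomorphic disks which converge to $\Delta$ uniformly on $\{|\tau|\le1\}$ as $\eps\to0$. Then, for all sufficiently small $\eps\ne0$, the germ of $I_j\circ\Phi_\eps\circ\Delta_\eps$ at $\tau=0$ has no holomorphic extension to $\{|\tau|<1\}$.
\end{Proposition}

\begin{proof}
{\em Step 1. Choice of the resonance.} Take a $\sigma$-invariant open set $T'\Subset T$ containing $Y$ and $\Delta(\{|\tau|\le1\})$. There is $c>0$ such that $|u|\ge c$ on $\partial T'\cap\overline\B$ and on $\Delta(\{|\tau|=1\})$.

Choose a rational number $p/q$ close to $\lambda$, with $\varkappa(p/q-\lambda)<0$, and put
$$
k=qa-pb,\qquad s=|p/q-\lambda|^{1/m}e^{i\pi/m}.
$$
Since $m\ge2$, the number $s$ is not real. Since $\lambda$ is irrational, we may assume that $|s|<c/2$ and $k_j\ne0$. By \eqref{eq:ram},
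\begin{equation}\label{eq:res}
\langle k,\nabla N\rangle=\varkappa q\,\langle b,\nabla N\rangle\,(w^m-s^m).
\end{equation}
Choose $r>0$ so small that $10r<|\im s|$, and the other $m$-th roots of $s^m$ are at distance greater than $7r$ from $s$. Define
$$
d=\min\Big\{6,\ \frac{|u-s|}r,\ \frac{|u-\bar s|}r\Big\}\ \mbox{ on }T'\cap\overline\B,\qquad d=6\ \mbox{ on }\overline\B\setminus T'.
$$
By the choice of $c$, this function is continuous, and clearly $d\circ\sigma=d$. The set $\{d<6\}$ consists of two disjoint tubes exchanged by $\sigma$, namely $V_+\subset\{|u-s|<6r\}$ and $V_-=\sigma(V_+)$. Furthermore, $d=6$ on $Y$ and at all real points, because $u$ takes real values there.

{\em Step 2. Regluing.} Let $K=\{\frac12\le d\le5\}$. By \eqref{eq:res}, the function $\langle k,\nabla N(I\circ\Phi)\rangle$ has no zeros on $K\cap V_+$. We apply Lemma \ref{lem:collar} on this compact set to the functions $I\circ\Phi$ and $e_k\circ\Phi$, and obtain $t_\eps$ and $\delta_\eps$. Near $K\cap V_-$ we put $\delta_\eps:=\sigma\circ\delta_{\bar\eps}\circ\sigma$.

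Let $\alpha_\eps,\beta_\eps$ be given by Lemma \ref{lem:glue}, applied to $\B$ and to a ball $\B''$ with $\B'\Subset\B''\Subset\B$. For small real $\eps$, define on $\B''$ the function
$$
H_\eps=\begin{cases}
H\circ\alpha_\eps&\mbox{on }\{d>2\},\\
(H+\eps\, e_{\pm k}\circ\Phi)\circ\beta_\eps&\mbox{on }\{d<3\}\cap V_\pm .
\end{cases}
$$
The two formulae agree on the overlap, by the first equality in \eqref{eq:delta} and Lemma \ref{lem:glue} (ii). So $H_\eps$ is holomorphic on $\B''$. It is real, since $\overline{e_k\circ\sigma}=e_{-k}$.

{\em Step 3. Admissibility and proof of (a).} Put
$$
\Phi_\eps=\Phi\circ\alpha_\eps\quad\mbox{on}\quad T_\eps=\{z\in\B''\mid d(z)>2,\ \alpha_\eps(z)\in T\}.
$$
Then $H_\eps=N(I\circ\Phi_\eps)$ on $T_\eps$, and $\Phi_\eps=\Id+O_2$ by Lemma \ref{lem:glue} (iii). Since $d=6$ at real points, $T_\eps$ contains a fixed complex neighbourhood of $\overline{\B'}\cap\R^{2n}$ for small $\eps$. This gives (a).

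Since $d=6$ on $Y$ and $\alpha_\eps$ is close to the identity, the zero set of $w(I\circ\Phi_\eps)$ in $T_\eps\cap\overline{\B'}$ equals
$$
\{z\in\overline{\B'}\mid d(z)\ge3,\ \alpha_\eps(z)\in Y\}.
$$
This set is compact. Thus $(H_\eps,\Phi_\eps)$ is admissible on $\B'$.

{\em Step 4. Proof of (b).} The function $u\circ\Delta$ maps $\{|\tau|<1,\ |u\circ\Delta|<c\}$ properly onto the disk of radius $c$, and is branched only over $0$. Therefore the set $\{d\circ\Delta\le\frac52\}$ is a nonempty finite union of disjoint closed disks, which do not contain $\tau=0$. Let $E$ be one of them, lying over $s$, and let $\tau_*\in E$ be the point with $u(\Delta(\tau_*))=s$.

For small $\eps$, the function $I_j\circ\Phi_\eps\circ\Delta_\eps$ is holomorphic on the domain $\{|\tau|<1,\ d\circ\Delta>\frac94\}$. This domain is connected and contains both $0$ and $\partial E$. Suppose that, for a sequence $\eps\to0$ with $\eps\ne0$, the germ in (b) extends to a holomorphic function $v_\eps$ on the unit disk. By the uniqueness of analytic continuation, $v_\eps=I_j\circ\Phi_\eps\circ\Delta_\eps$ near $\partial E$.

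The functions
$$
I^\eps=I\circ\Phi\circ\beta_\eps\circ\Delta_\eps,\qquad e^\eps=e_k\circ\Phi\circ\beta_\eps\circ\Delta_\eps,\qquad
g_\eps=\frac{v_\eps-I_j^\eps}{k_j}
$$
are holomorphic near $E$. By the second equality in \eqref{eq:delta} and Lemma \ref{lem:glue} (ii), we have $g_\eps=t_\eps\circ\beta_\eps\circ\Delta_\eps$ near $\partial E$. Hence $|g_\eps|\le C|\eps|$ on $\partial E$, with $C$ independent of $\eps$. By the maximum principle, the same estimate holds on $E$. By \eqref{eq:t}, the identity
$$
N(I^\eps+g_\eps k)=N(I^\eps)+\eps e^\eps
$$
holds near $\partial E$, and therefore on the whole of $E$. Dividing by $\eps$, we get
$$
e^\eps(\tau_*)=\langle k,\nabla N(I^\eps(\tau_*))\rangle\,\frac{g_\eps(\tau_*)}{\eps}+O(\eps).
$$
As $\eps\to0$, the right-hand side tends to $0$ by \eqref{eq:res}. The left-hand side tends to $e_k(\Phi(\Delta(\tau_*)))$, which is nonzero by the definition of a test disk. This contradiction proves (b).
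\end{proof}

\section{Proof of Theorems \ref{thm:flow} and \ref{thm:map}}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:flow}}\label{subsec:flow}

{\em Step 1.} Let $R$ be so small that $I$ maps the closed complex ball of radius $2R$ into $\mathcal D$. Denote by $\B_\nu$ the ball of radius $R(1+2^{-\nu})$, $\nu\ge0$, and by $Q$ the closed real ball of radius $R$. We may assume that $\rho<\frac12$. The pair $(H_0,\Phi_0)=(N(I),\Id)$ is admissible on $\B_0$.

For a smooth function $f$ near the origin and a multi-index $\mu$, denote by $[f]_\mu$ the corresponding Taylor coefficient. We construct, by induction on $\nu\ge1$, pairs $(H_\nu,\Phi_\nu)$ admissible on $\B_\nu$ and multi-indices $\mu_\nu$ with $|\mu_\nu|\ge\nu$, such that
\begin{equation}\label{eq:close}
\sup_{\B_\nu}|H_\nu-H_{\nu-1}|\le2^{-\nu}\rho,\qquad
\|\Phi_\nu-\Phi_{\nu-1}\|_{C^\nu(Q)}\le2^{-\nu}\rho,
\end{equation}
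\begin{equation}\label{eq:big}
\big|[I_j\circ\Phi_\nu]_{\mu_l}\big|>l^{\,|\mu_l|}\qquad\mbox{for all }1\le l\le\nu .
\end{equation}

{\em Step 2.} Suppose $(H_{\nu-1},\Phi_{\nu-1})$ is given. The map $\Phi_{\nu-1}$ is invertible near the origin. Choose a vector $v\in\C^{2n}$ such that all $\xi_l(v),\eta_l(v)$ are nonzero and $w(I(\tau v))\not\equiv0$; a generic vector has these properties. For small $c>0$, the map $\Delta(\tau)=\Phi_{\nu-1}^{-1}(c\tau v)$ is a test disk contained in $\B_\nu$ and in the polydisk of radius $1/\nu$.

Apply Proposition \ref{pro:step} with $\B'=\B_\nu$ and $\Delta_\eps=\Delta$, and let $(H_\nu,\Phi_\nu)$ be the resulting pair for a small real $\eps\ne0$. By part (a) of the proposition and the Cauchy estimates, \eqref{eq:close} holds. The strict inequalities \eqref{eq:big} with $l<\nu$ persist for the same reason. By part (b), the Taylor series of $I_j\circ\Phi_\nu$ does not converge in the polydisk of radius $1/\nu$. So infinitely many of its coefficients satisfy $|[I_j\circ\Phi_\nu]_\mu|>\nu^{|\mu|}$, and we choose $\mu_\nu$ among the corresponding multi-indices. This completes the induction.

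{\em Step 3.} By \eqref{eq:close}, the functions $H_\nu$ converge uniformly on the complex ball of radius $R$ to a real holomorphic function $H$ with $|H-N(I)|\le\rho$. The maps $\Phi_\nu$ converge in $C^\infty(Q)$ to a symplectic map $\Phi=\Id+O_2$. Since $\Phi$ is $C^1$-close to the identity on the convex set $Q$, it is an embedding. Passing to the limit, we obtain $H=N(I\circ\Phi)$ on the interior of $Q$. This proves (a) and (b).

The Taylor series of $\Phi$ is a normalizing transformation of $H$. Hence the formal action $\hat I_j$ is the Taylor series of $I_j\circ\Phi$. By \eqref{eq:big}, we have $|[\hat I_j]_{\mu_l}|\ge l^{|\mu_l|}$ for all $l$, so $\hat I_j$ diverges. The remaining assertions of (c) follow from the uniqueness of the formal actions (\S\ref{sec:results}) and from Ito's theorem.
\qed

\subsection{Proof of Theorem \ref{thm:map}}

{\em Step 1.} Take $n=2$ and
$$
N(I)=I_1+\frac1{2\pi}\int_0^{I_2}\theta(s)\,\ddd s .
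$$
Let $m\ge2$ be the order of vanishing of $\theta-\theta(0)$. Then $(\theta(s)-\theta(0))/2\pi=\varkappa\,w(s)^m$ for a sign $\varkappa$ and a real-analytic $w$ with a simple zero at $0$. So \eqref{eq:ram} holds with $a=(0,1)$, $b=(1,0)$ and $w=w(I_2)$. We take $j=2$.

Choose $R$ as in \S\ref{subsec:flow}, and fix $h>0$ so small that the periodic orbit $\{I_1=h,\ I_2=0\}$ lies in the interior of $Q$. Let $H$ be a real holomorphic function close to $N(I)$ on the complex ball of radius $R$. Near the point $(x_1,y_1,x_2,y_2)=(\sqrt{2h},0,0,0)$, the set
$$
S_H=\{y_1=0,\ H=h\}
$$
is a holomorphic graph over a fixed bidisk in the variables $(x_2,y_2)$. We use these variables as coordinates on $S_H$, so that $\Omega|_{S_H}=\ddd x_2\wedge\ddd y_2$. The first return map $P_H$ of the real part of $S_H$ is real-analytic and area-preserving.

Suppose moreover that $H=N(I\circ\Phi)$, where $\Phi$ is a smooth symplectic map $C^1$-close to the identity on $Q$. Then $\Phi(S_H\cap\R^4)$ is transverse to the above periodic orbit in the level $\{N=h\}$. Sliding it along the flow of $N$ to the section $\{y_1=0\}$, we obtain a smooth area-preserving conjugacy $\psi$ from $P_H$, near its fixed point $z_H$, to $T_\theta$. Since the flow preserves $I_2$, we have
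\begin{equation}\label{eq:action}
I_2\circ\psi=(I_2\circ\Phi)|_{S_H}.
\end{equation}
The point $z_H$ and the Taylor coefficients of the function \eqref{eq:action} at $z_H$ depend continuously on $H$ and on $\Phi\in C^\infty(Q)$.

{\em Step 2.} We repeat the induction of \S\ref{subsec:flow} with a small $\rho$, but now $[\,\cdot\,]_\mu$ in \eqref{eq:big} denotes the Taylor coefficients of the restriction to $S_{H_\nu}$ at the point $z_{H_\nu}$.

Only the choice of the disks changes. Write $(H,\Phi)=(H_{\nu-1},\Phi_{\nu-1})$. The functions $\xi_2\circ\Phi$ and $\eta_2\circ\Phi$ are holomorphic coordinates on $S_H$ centred at $z_H$, while $\xi_1\circ\Phi$ and $\eta_1\circ\Phi$ do not vanish at $z_H$. Hence, for small $c>0$, the equations
$$
\xi_2\circ\Phi=\eta_2\circ\Phi=c\tau
$$
define a test disk $\Delta$ in $S_H$. We take $c$ so small that, in the coordinates $(x_2,y_2)$, this disk lies in the bidisk of radius $1/(2\nu)$ centred at $z_H$. Let $\Delta_\eps$ be the disk in $S_{H_\eps}$ with the same coordinates $(x_2,y_2)$. Then $\Delta_\eps\to\Delta$ and $z_{H_\eps}\to z_H$ as $\eps\to0$.

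The function $(I_2\circ\Phi_\eps)|_{S_{H_\eps}}$ is holomorphic on a small bidisk, independent of $\eps$, which contains both $z_{H_\eps}$ and $\Delta_\eps(0)$. Suppose its Taylor series at $z_{H_\eps}$ converged in the bidisk of radius $1/\nu$. Then the sum of this series, composed with $\Delta_\eps$, would extend the germ of $I_2\circ\Phi_\eps\circ\Delta_\eps$ to the unit disk. For small $\eps\ne0$ this contradicts Proposition \ref{pro:step} (b). So we can choose $\mu_\nu$ as before.

{\em Step 3.} Let $(H,\Phi)$ be the limit pair, and put $P=P_H$. By Step 1, the map $P$ satisfies (a). By Step 2, the Taylor series of the function \eqref{eq:action} at the fixed point diverges.

As in \S\ref{sec:results}, this series does not depend on the formal area-preserving conjugacy $\psi$ from $P$ to a normal form. Indeed, another conjugacy gives a series in $I_2\circ\psi$ with a $2\pi$-periodic flow and a positive quadratic part, and such a series equals $I_2\circ\psi$. So no such conjugacy converges. By Ito's theorem, $P$ has no non-constant analytic first integral. This proves (b).
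\qed

\end{document}
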